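\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tnh}{th}
\DeclareMathOperator{\cth}{cth}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cE{{\cal E}}
\def\cK{{\cal K}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Form factors of the Ising model in a magnetic field:\\
Free field construction and convergence of the spectral series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The form factor series for two-point functions in the $E_8$ scattering theory, which describes the critical Ising model in a magnetic field, are proved to converge at all nonzero Euclidean distances, and as tempered distributions in Minkowski space. All eight particles are included. The result holds for the spin and energy operators and for every solution of the form factor equations with uniformly bounded power growth. Reflection relations for descendant operators show that each such solution has a free field representation with exponentially bounded coefficients. A maximum principle then bounds every form factor by a product of explicit repulsive pair factors. We also prove that the spin and energy solutions satisfy the $E_8$ fusion constraint for any number of particles.
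\end{abstract}

\section{Introduction}

According to Zamolodchikov~\cite{Z}, the scaling limit of the critical Ising model in a magnetic field is an integrable theory of eight particles related to the Lie algebra $E_8$. The lower part of its spectrum has been observed by neutron scattering~\cite{Coldea}. Its correlation functions are calculated by solving the form factor axioms~\cite{KW,Sbook} and summing over intermediate states. This was done for the first few states by Delfino and Mussardo~\cite{DM} for the spin operator $\sigma$, and by Delfino and Simonetti~\cite{DS} for the energy operator $\varepsilon$ (see also~\cite{DGM}). The truncated sums agree very well with numerical data, and there is a heuristic explanation of this fact~\cite{CM}. The convergence of the series has remained an open problem.

Little is known on convergence in other models with a nonconstant $S$ matrix. Kozlowski~\cite{K} proved it for space-like two-point functions of the sinh-Gordon model, which has one particle and no bound states. He also reports an unpublished proof by Smirnov for one correlation function of the Lee--Yang model, again a theory of a single particle. In the recent works~\cite{KS1,KS2} convergence in other situations is assumed or left open. In the $E_8$ theory the heavy particles are the main difficulty. Their form factors are residues of those of the lightest particle, and after the residues are taken the individual terms of the known formula need not be even locally square integrable.

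We start from the construction of Feigin and Lashkevich~\cite{FL}. They describe descendant operators in the sinh-Gordon model by inserting a commutative algebra of power sums into the free field representation. They then prove reflection relations by expanding the form factors of exponential operators at large rapidities. The lightest $E_8$ particle scatters like the particle of the Bullough--Dodd model at an imaginary coupling. The free field representation for that model is due to Brazhnikov and Lukyanov~\cite{BL} (see also~\cite{Ac}). Alekseev applied it to the lightest Ising particle~\cite{A1}, and carried over the results of~\cite{FL} to the Bullough--Dodd model at generic parameters~\cite{A2}.

Here we use the reflection relations as a tool for estimates. Together with one fusion equation of the $E_8$ theory they force any operator to have a rational generating function. This represents its form factors by a gas of particles of three colours with exponentially bounded weights. We estimate this gas on the lines $\Im\theta=\pm\pi/2$, where its energy is positive up to a term that is odd under the exchange of the lines. Heavy particles are symmetric strings between the lines, so that the odd term drops out of the Poisson integral. The outcome is Theorem~\ref{th-bound} and Corollary~\ref{cor-conv}. They concern the two-point series of the bootstrap approach. We do not consider multipoint functions or the limit from the lattice.

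\section{Particle and operator contents of the model}

\subsection{Particles}

We shall use the notation
$$
\eta=\frac{\i\pi}{30},\qquad q=\e^\eta,\qquad \theta_{ij}=\theta_i-\theta_j,\qquad
c_k=\ch\frac{\pi kt}{30},\qquad s_k=\sh\frac{\pi kt}{30}.
$$
The particles are labelled by $a=1,\ldots,8$ and have masses $1=m_1<\ldots<m_8$. The $S$ matrix of two lightest particles is
\begin{equation}
S(\theta)=\frac{f(\theta)}{f(-\theta)},\qquad
f(\theta)=\tnh\frac\theta2\prod_{u=2,12,20}\cth\frac{\theta-u\eta}2.
\end{equation}
Modulo $2\pi\i$ it has simple poles at $u\eta$, $u=2,10,12,18,20,28$, and simple zeros at the opposite points. By comparing zeros and poles we get
\begin{equation}
f(\theta+10\eta)f(\theta-10\eta)=f(\theta),\qquad f(\theta+30\eta)f(\theta)=1.
\label{feq}
\end{equation}

We need the following fusions $ab\to c$, each of which corresponds to a simple pole of $S_{ab}$ at $\theta=u\eta$~\cite{Z,DM}:
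\begin{equation}
\begin{array}{c|ccccccccc}
ab&11&11&11&22&13&22&15&17&12\\
c&1&2&3&4&5&6&7&8&2\\\hline
u&20&12&2&14&3&2&4&5&18
\end{array}
\label{fusions}
\end{equation}
The seven middle columns present the particle $a$ of rapidity $\theta$ as the string of lightest particles $\theta+\eta U_a$, where
\begin{equation}
\begin{aligned}
U_1&=\{0\},&U_2&=\{\pm6\},&U_3&=\{\pm1\},&U_4&=\{\pm1,\pm13\},\\
U_5&=\{0,\pm2\},&U_6&=\{\pm5,\pm7\},&U_7&=\{\pm1,\pm3\},&U_8&=\{0,\pm2,\pm4\}.
\end{aligned}
\label{strings}
\end{equation}
It will be essential that these sets are symmetric and lie inside the interval $(-15,15)$. Let
\begin{equation}
f_{ab}(\theta)=\prod_{u\in U_a}\prod_{u'\in U_b}f(\theta+(u-u')\eta).
\end{equation}
For each column of (\ref{fusions}) the function $f_{ab}$ has a simple pole at $u\eta$.

\subsection{Operators}

Let $\kappa=2\cos\frac{2\pi}{15}$, $[u]=\ch\theta-\ch u\eta$, and
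\begin{equation}
\phi(\theta)=\frac{2\ch\theta-2+\kappa^2}{2\ch\theta-1}=\frac{[22]}{[10]},\qquad
\phi_u(\theta)=\phi(\theta+u\eta),\qquad
\gamma=\Res_{\theta=10\eta}\phi(\theta)=\frac{\kappa^2-1}{\i\sqrt3}.
\label{phidef}
\end{equation}
All Fourier representations of trigonometric functions below follow from the formula
\begin{equation}
\log\left|\frac{\sh\frac12(\theta+u\eta)}{\sh\frac12(\theta+v\eta)}\right|
=\int_0^\infty\frac{dt}t\,\frac{c_{30-|v|}-c_{30-|u|}}{s_{30}}\cos\theta t,
\qquad\theta\in\R,\quad|u|,|v|\le60.
\label{fourier}
\end{equation}
Define an even function in the strip $|\Im\theta|<2\pi/3$ by
\begin{equation}
r(\theta)=\exp\left(-2\int_0^\infty\frac{dt}t\,\frac{c_{20}-c_8}{s_{30}(2c_{10}-1)}\cos\theta t\right).
\label{rdef}
\end{equation}
By (\ref{fourier}) it satisfies the first of the equations
\begin{equation}
r(\theta+10\eta)r(\theta-10\eta)=\frac{r(\theta)}{\phi(\theta)},\quad
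r(\theta+30\eta)r(\theta)=\frac1{\phi_{10}(\theta)\phi_{20}(\theta)},\quad
r(\theta+60\eta)=\frac{r(\theta)}{S(\theta)}.
\label{req}
\end{equation}
The other two follow from it, since $S=\phi_{-10}\phi_{-20}/\phi_{10}\phi_{20}$. These equations continue $r$ to a meromorphic function, which tends to $1$ exponentially as $\Re\theta\to\pm\infty$. For $|\Im\theta|<32|\eta|$ it is holomorphic, and its only zeros there are simple ones at $\pm20\eta$, $\pm30\eta$. It is finite and nonzero at $36\eta$ and has a pole at $48\eta$.

The product $fr$ solves the two-particle monodromy equations and carries the poles at $2\eta$ and $12\eta$. Hence the standard parametrization~\cite{DM,DGM,A1} of the form factors of lightest particles can be written as
\begin{equation}
F_{1\ldots1}(\Theta)=\lambda_1^N\prod_{i<j}f(\theta_{ij})\cdot P(\Theta),\qquad
P(\Theta)=r(0)^{N/2}\prod_{i<j}r(\theta_{ij})\cdot J(\Theta),
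\label{PJ}
\end{equation}
where $\Theta=(\theta_1,\ldots,\theta_N)$ and $\lambda_1^2=\i f'(0)$. Here $J(\Theta)$, $N=0,1,\ldots$, are symmetric rational functions of $x_i=\e^{\theta_i}$. We impose three conditions on them.

1. For $x_i\ne0,\infty$ the only singularities of $J$ are simple poles at $\theta_{ij}=\pm20\eta,\,30\eta$ modulo $2\pi\i$. Thus $P$ is holomorphic when all $|\Im\theta_{ij}|\le\pi$. It satisfies
\begin{equation}
P(\theta+10\eta,\theta-10\eta,\Theta)=P(\theta,\Theta),\qquad
P(\theta+30\eta,\theta,\Theta)=\Bigl(1-\prod_jS(\theta-\theta_j)\Bigr)P(\Theta).
\label{Prec}
\end{equation}
In view of (\ref{feq}) these are the axioms for the fusion $11\to1$ and for the kinematic pole.

2. There is an integer $n\ge0$, independent of $N$, such that for all $k\le N$ and generic $\Theta$
\begin{equation}
J(\theta_1+\Lambda,\ldots,\theta_k+\Lambda,\theta_{k+1},\ldots,\theta_N)=O(\e^{n|\Lambda|})
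\quad\text{as }\Lambda\to\pm\infty.
\label{growth}
\end{equation}
This is the usual growth restriction for an operator of finite dimension (cf.~\cite{DM,DN}).

3. There is a constant $c_*$ such that
\begin{equation}
P(\theta+12\eta,\theta,\theta-12\eta,\Theta)=c_*P(\theta+6\eta,\theta-6\eta,\Theta).
\label{closure}
\end{equation}
This is the axiom for the fusion $12\to2$. The value of $c_*$ plays no role in our estimates.

We call such a sequence $J$ an \emph{operator of level at most $n$}. The bound state axiom says that the residue of $F_{\ldots ab\ldots}$ is a constant multiple of $F_{\ldots c\ldots}$. For the seven middle columns of (\ref{fusions}) the pole comes from $f_{ab}$ alone, so that
\begin{equation}
F_{a_1\ldots a_N}(\Theta)=\prod_i\lambda_{a_i}\prod_{i<j}f_{a_ia_j}(\theta_{ij})\cdot
P(\theta_1+\eta U_{a_1},\ldots,\theta_N+\eta U_{a_N})
\label{heavy}
\end{equation}
with some constants $\lambda_a$.

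We have used only a part of the axioms. Therefore everything proved below applies to any solution of the full system that obeys (\ref{growth}). In the Appendix we show that $\sigma$ and $\varepsilon$ are operators of level $0$, with $c_*=1$.

\subsection{Spectral series}

The Euclidean two-point function of an operator and its conjugate at the distance $x$ is given by the series
\begin{equation}
G(x)=\sum_{N=0}^\infty G_N(x),\qquad
G_N(x)=\frac1{N!}\sum_{a_1,\ldots,a_N}\int_{\R^N}\frac{d^N\theta}{(2\pi)^N}\,
|F_{a_1\ldots a_N}(\Theta)|^2\,\e^{-x\cE},
\label{series}
\end{equation}
where $\cE=\sum m_{a_i}\ch\theta_i$. In Minkowski space the factor $\e^{-x\cE}$ is replaced by $\e^{-\i p_\mu x^\mu}$, where $p$ is the total momentum.

\begin{theorem}\label{th-bound}
For any operator of level at most $n$ and any $\delta\in(0,1)$ there is a constant $C$ such that
\begin{equation}
|F_{a_1\ldots a_N}(\Theta)|\le C^N\cE^{2n}\prod_{i<j}|f_{a_ia_j}(\theta_{ij})|^{1-\delta}
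\label{bound}
\end{equation}
for all $N\ge1$, all $a_1,\ldots,a_N$ and all real rapidities. Besides, for real $\theta$
\begin{equation}
|f_{ab}(\theta)|\le1,\qquad|f_{aa}(\theta)|\le\Bigl|\tnh\frac{15\theta}2\Bigr|.
\label{repulsion}
\end{equation}
\end{theorem}

The proof is prepared in Sections~\ref{sec-ff} and~\ref{sec-refl} and completed in Section~\ref{sec-proof}.

\begin{corollary}\label{cor-conv}
For any operator the series (\ref{series}) converges at every $x>0$. More precisely, for each $x_0>0$ there are $C,c,K>0$ such that
$$
G_N(x)\le C\e^{-cN^2/\log N}\quad(x\ge x_0,\ N\ge2),\qquad
G(x)\le C(1+x^{-K})\quad(x>0).
$$
The Minkowski series converges in the space of tempered distributions on the whole plane, including the time-like region. The same is true for the series for two different operators.
\end{corollary}

To derive the corollary, let $n_k$ be the number of rapidities in $[k,k+1)$. At least $n_k^2/16-n_k/2$ pairs of them belong to particles of the same kind. Hence (\ref{repulsion}) gives
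\begin{equation}
Q\equiv-\sum_{i<j}\log|f_{a_ia_j}(\theta_{ij})|\ge
b\Bigl(\frac1{16}\sum_kn_k^2-\frac N2\Bigr),\qquad b=-\log\tnh\frac{15}2>0.
\label{superstable}
\end{equation}
Since $Q\ge0$ and $\cE^{4n}\e^{-x\cE/2}\le Cx^{-4n}$, we have
$$
\sum_{N\ge1}G_N(x)\le Cx^{-4n}\exp\Bigl(C\int d\theta\,\e^{-\frac x2\ch\theta}\Bigr).
$$
The integral is $O(\log\frac1x)$ as $x\to0$, which proves the power bound.

If at least half of the rapidities satisfy $|\theta_i|\le2\log N$, then $Q\ge cN^2/\log N-bN/2$ by (\ref{superstable}). Otherwise $\cE\ge N^3/4$. In both cases $\e^{-Q-x\cE/4}\le C^N\e^{-cN^2/\log N}$ for $x\ge x_0$. Inserting this into the previous estimate, with $\delta=1/2$, we get the bound on $G_N$.

The terms of the Minkowski series are Fourier transforms of positive measures on the forward cone. The sum of these measures gives the set $p^0\le E$ a mass of at most $\e\,G(1/E)$. Hence it is tempered, and the series converges by dominated convergence. The case of two operators follows from the Cauchy--Schwarz inequality.

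\section{Form factors from free field representation}
\label{sec-ff}

In this section $\kappa$ is arbitrary, and $\phi$ is given by the first expression in (\ref{phidef}). The construction is that of~\cite{BL,FL,A1,A2}, written in the form we need.

\subsection{Exponential and descendant operators}

Give each rapidity $\theta$ a colour $\nu\in\{+1,0,-1\}$ and a set of \emph{screening points}. This set is empty for $\nu=+$, it is $\{\theta+10\eta\}$ for $\nu=0$, and it is $\{\theta+10\eta,\theta+20\eta\}$ for $\nu=-$. The pair functions of the vertex operators are
\begin{equation}
W_{\nu\nu'}(\theta-\theta')=\prod_\zeta\phi(\zeta-\theta')\prod_{\zeta'}\phi(\theta-\zeta')
\prod_{\zeta,\zeta'}\frac{\phi}{\phi_{10}\phi_{-10}}(\zeta-\zeta'),
\label{Wrule}
\end{equation}
where $\zeta$ and $\zeta'$ run over the screening points of $(\theta,\nu)$ and $(\theta',\nu')$. Explicitly,
\begin{equation}
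\begin{gathered}
W_{++}=W_{--}=1,\qquad W_{00}=\phi,\qquad W_{+0}=W_{0-}=\phi_{-10},\qquad W_{0+}=W_{-0}=\phi_{10},\\
W_{+-}=\phi_{-10}\phi_{-20},\qquad W_{-+}=\phi_{10}\phi_{20}.
\end{gathered}
\label{Wtable}
\end{equation}

Let $\cB$ be the algebra of polynomials in the variables $y_k,v_k$, where $k$ runs over nonzero integers. Let $\cA$ be its subalgebra generated by
$$
p_k=y_k-\bigl(2\cos\tfrac{\pi k}3-1\bigr)v_k.
$$
A monomial has the level $(l,\bar l)$ if its positive subscripts sum to $l$ and its negative ones sum to $-\bar l$. Let $\cB_n$ be the finite-dimensional space spanned by the monomials with $l,\bar l\le n$. It is invariant under translations of the variables.

For $g\in\cB$ denote by $g(\Theta,\nu)$ its value at $y_k=\sum_i\e^{k\theta_i}$, $v_k=\sum_\zeta\e^{k\zeta}$, where the last sum is over all screening points. Define
\begin{equation}
J^g_\rho(\Theta)=\sum_{\nu_1,\ldots,\nu_N}\rho^{\nu_1+\cdots+\nu_N}\kappa^{\#\{i\,|\,\nu_i=0\}}\,
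g(\Theta,\nu)\prod_{i<j}W_{\nu_i\nu_j}(\theta_{ij}).
\label{Jdef}
\end{equation}
The function $J_\rho=J^1_\rho$ corresponds to an exponential operator, and the elements of $\cA$ correspond to its descendants. The functions (\ref{Jdef}) are symmetric, and for $g\in\cB_n$ they satisfy (\ref{growth}).

\subsection{Analytic properties of the functions $J^g_\rho$}

The terms of (\ref{Jdef}) have simple poles at $\theta_{12}=0,\pm10\eta,\pm20\eta,30\eta$. The pole at $0$ cancels by symmetry. At $10\eta$ the singular colourings are $(0,0)$ and $(+,-)$. They have the same screening points and the opposite residues $\pm\kappa^2\gamma$, so by (\ref{Wrule}) this pole cancels too.

For $\theta_{1,2}=\theta\pm10\eta$ the singular colourings are $(+,0)$, $(+,-)$, $(0,-)$. Their weighted residues are $\kappa\gamma$ times $\rho$, $\kappa$, $\rho^{-1}$. Their screening points are those of a single rapidity $\theta$ of colour $+$, $0$, $-$, together with an extra point $\theta$. From (\ref{Wrule}) we obtain
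\begin{equation}
\Res_{\theta'=\theta}J^g_\rho(\theta'+10\eta,\theta-10\eta,\Theta)
=\kappa\gamma\prod_j\phi(\theta-\theta_j)\cdot J_\rho^{\tau_\theta g}(\theta,\Theta).
\label{resB}
\end{equation}
Here $\tau_\theta$ is the translation $y_k\to y_k+(2\cos\frac{\pi k}3-1)\e^{k\theta}$, $v_k\to v_k+\e^{k\theta}$. It acts trivially on $\cA$.

At $30\eta$ the singular colourings are $(\pm,\mp)$, with the residues $\pm\gamma\phi(20\eta)$. Such a pair contributes nothing to $p_k$, and its total factor in (\ref{Wrule}) with any other screening point is $1$. Hence for $g\in\cA$
\begin{equation}
\Res_{\theta'=\theta}J^g_\rho(\theta'+30\eta,\theta,\Theta)
=\gamma\phi(20\eta)\Bigl(\prod_j(\phi_{10}\phi_{20})(\theta-\theta_j)
-\prod_j(\phi_{-10}\phi_{-20})(\theta-\theta_j)\Bigr)J^g_\rho(\Theta).
\label{resK}
\end{equation}
At the Ising value of $\kappa$ the equations (\ref{req}) give $\kappa\gamma\,r(0)^{1/2}r'(20\eta)=1$ and $\gamma\phi(20\eta)r(0)r'(30\eta)=1$, and they turn (\ref{resB}), (\ref{resK}) into (\ref{Prec}). Thus for $g\in\cA\cap\cB_n$ the functions $J^g_\rho$ satisfy the conditions 1 and~2.

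For $g=1$ we also have
\begin{equation}
J_\rho(\theta,\Theta)\to\xi J_\rho(\Theta)\quad\text{as }\theta\to\pm\infty,\qquad\xi=\rho+\kappa+\rho^{-1}.
\label{cluster}
\end{equation}
The residues and this limit determine $J_\rho$ recursively in $N$. Therefore, as in~\cite{FL,A1},
\begin{equation}
J_\rho=J_{1/\rho}.
\label{exprefl}
\end{equation}

\section{Reflection relations and completeness}
\label{sec-refl}

\subsection{General setup}

Return to the Ising value of $\kappa$. Let $h=\sum_{m\ge m_0}h_m\rho^{-m}$ be a formal Laurent series with coefficients in $\cB_n$. Denote by $\langle h\rangle$ the coefficient of $\rho^0$ in $J^{h}_\rho$:
\begin{equation}
\langle h\rangle(\Theta)=\sum_{\nu_1,\ldots,\nu_N}\kappa^{\#\{i\,|\,\nu_i=0\}}\,
h_{\nu_1+\cdots+\nu_N}(\Theta,\nu)\prod_{i<j}W_{\nu_i\nu_j}(\theta_{ij}).
\label{bracket}
\end{equation}
Rational functions of $\rho$ will be identified with their expansions at infinity.

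\begin{theorem}\label{th-complete}
Any operator of level at most $n$ has the form $J=\langle g\rangle$, where $g=\sum_{m\ge0}g_m\rho^{-m}$, $g_m\in\cA\cap\cB_n$, is a rational function of $\rho$. In particular, $\|g_m\|\le C^{m+1}$ in any norm on $\cB_n$.
\end{theorem}

First we construct $g$ as a formal series. Suppose that $g_0,\ldots,g_{m-1}$ are chosen so that $J-\sum_{k<m}\langle g_k\rho^{-k}\rangle$ vanishes for $N<m$. This difference satisfies the conditions 1 and 2. For $N=m$ its residues vanish, so it is a symmetric Laurent polynomial in $x_1,\ldots,x_m$. By (\ref{growth}), in each of its monomials the positive exponents sum to at most $n$ and the negative ones to at least $-n$.

A symmetrized monomial is a linear combination of products of power sums, whose subscripts are obtained by splitting the exponents into groups and adding them within each group. Hence our polynomial is the value of some $g_m\in\cA\cap\cB_n$ at $p_k=\sum_ix_i^k$. On the other hand, $\langle g_m\rho^{-m}\rangle$ vanishes for $N<m$. For $N=m$ it is equal to this value, since only the colouring $(+,\ldots,+)$ contributes. This completes the induction.

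The rest of the section proves that $g$ is rational.

\subsection{Injectivity}

\begin{lemma}\label{lem-inj}
If $h=\sum_{m\ge4n}h_m\rho^{-m}$, $h_m\in\cB_n$, and $\langle h\rangle=0$, then $h=0$.
\end{lemma}

Let $h_m$ be the first nonzero coefficient. Take $\langle h\rangle$ with $m+2n$ arguments and apply (\ref{resB}) to $2n$ disjoint pairs of them. We get $\langle\tau_{\theta_1}\cdots\tau_{\theta_{2n}}h\rangle(\theta_1,\ldots,\theta_m)=0$. Only the colouring $(+,\ldots,+)$ contributes. Hence $h_m$ vanishes at
$$
v_k=\sum_{i\le2n}x_i^k,\qquad y_k=2\cos\tfrac{\pi k}3\cdot v_k+\sum_{2n<i\le m}x_i^k,\qquad0<|k|\le n.
$$
The power sums with $0<|k|\le n$ of at least $2n$ variables are algebraically independent, since their Jacobian is a generalized Vandermonde determinant. As $m\ge4n$, we obtain $h_m=0$, a contradiction.

It follows that the functions $J^g_\rho$, with $g$ running over a basis of $\cB_n$, are linearly independent over $\C(\rho)$. Indeed, a linear relation can be multiplied by a high power of $\rho^{-1}$.

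\subsection{Reflection property}

\begin{lemma}\label{lem-refl}
There is an operator $T(\rho)$ on $\cB_n$, rational in $\rho$, such that $J^g_{1/\rho}=J_\rho^{T(\rho)g}$ for all $g\in\cB_n$.
\end{lemma}

For generic $\kappa$ we follow the argument of~\cite{FL}. Call $e\in\cB_n[\rho,\rho^{-1}]$ self-dual if $J_\rho^{e(\rho)}$ is invariant under $\rho\to1/\rho$. Take two generic sets $Z$, $Z'$ of $n$ rapidities each, and expand the function
$$
J_\rho(Z+\Lambda,\Theta,Z'-\Lambda')
$$
in $\e^{-\Lambda}$ and $\e^{-\Lambda'}$. For large $\Re\theta$ we have $\log\phi(\pm\theta)=\sum_{k>0}b_k\e^{-k\theta}$, where $b_k$ is a polynomial in $\kappa$ of degree $2k$. By (\ref{Wrule}) the factors that connect $Z$ and $Z'$ with $\Theta$ expand in the sums $y_k$, $v_k$ of the set $\Theta$. Hence the coefficient of $\e^{-l\Lambda-\bar l\Lambda'}$ has the form $J_\rho^{e(\rho)}(\Theta)$. The element $e$ does not depend on $N$ and contains only levels not exceeding $(l,\bar l)$. By (\ref{exprefl}) it is self-dual.

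The highest power of $\rho$ in $e$ comes from the colour $+$ on all of $Z$ and $Z'$. Its coefficient is the level $(l,\bar l)$ part of
$$
\exp\sum_{k>0}b_k\Bigl(v_k\sum_{z\in Z}\e^{-kz}+v_{-k}\sum_{z\in Z'}\e^{kz}\Bigr).
$$
Suppose that $b_1\cdots b_n\ne0$. The power sums with $k\le n$ here are algebraically independent. Hence, as $Z$ and $Z'$ vary, these coefficients span all monomials in the variables $v_k$ of the level $(l,\bar l)$. Multiplication by $y_k$ preserves self-duality, because $y_k$ does not depend on the colours. So there are self-dual elements $e_i(\rho)$ whose leading coefficients form a basis of $\cB_n$. They form a basis over $\C(\rho)$, and we set $T(\rho)e_i(1/\rho)=e_i(\rho)$.

The Ising value is not generic, since $b_5=0$ there. By the linear independence proved above, we may choose a basis $g_j$ of $\cB_n$ and points $\Theta^{(i)}$ so that the matrix $M(\rho,\kappa)=(J^{g_j}_\rho(\Theta^{(i)}))$ is invertible over $\C(\rho)$ at the Ising value. Its entries are polynomials in $\kappa$, and for generic $\kappa$ we have $T=M(\rho,\kappa)^{-1}M(1/\rho,\kappa)$. This expression is regular at the Ising value, so the reflection relation extends there by continuity.

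\subsection{Proof of Theorem~\ref{th-complete}}
\label{sec-wheel}

Let $\Omega=\eta\{0,\pm12,\pm24\}$. We claim that any operator satisfies the wheel condition
\begin{equation}
J(\Omega,\Theta)=0.
\label{wheel}
\end{equation}
Indeed, from (\ref{closure}), (\ref{Prec}) and $S(-12\eta)=0$ we get
$$
P(\eta\{-12,0,12,24\},\theta,\Theta)=c_*P(\eta\{-6,6,24\},\theta,\Theta)=c_*P(6\eta,\theta,\Theta).
$$
Let $\theta\to-24\eta$, with $\Theta$ generic. The right hand side stays finite. On the left the factor $r(24\eta-\theta)$ has a pole, the other factors $r$ do not vanish, and $J$ is regular. This proves (\ref{wheel}).

Now substitute $\Omega$ into (\ref{bracket}). No term is singular there. A nonconstant colouring of $\Omega$ contains a pair with $\theta_{ij}=12\eta$ modulo $2\pi\i$ and $\nu_i<\nu_j$. It drops out, since $\phi(22\eta)=0$. A constant colouring does not interact with $\Theta$, since $\prod_{k=0}^4\phi(\theta+12k\eta)=1$. Therefore
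\begin{equation}
\langle h\rangle(\Omega,\Theta)=\langle wh\rangle(\Theta),\qquad
w=\rho^5w_++\kappa'w_0+\rho^{-5}w_-,
\label{wop}
\end{equation}
where $\kappa'$ is a constant and $w_\nu$ are translations of the variables $y_k,v_k$.

Let $\cK$ be the space of Laurent series $h$ with $\langle h\rangle=0$, and let $\cK_0$ be the subspace of rational ones. By (\ref{wop}) the operator $w$ preserves $\cK$, and by (\ref{wheel}) we have $wg\in\cK$. Thus $w^jg\in\cK$ for all $j\ge1$.

The space $\cK/\cK_0$ is finite-dimensional. To see this, note that the constant term of a Laurent polynomial is invariant under $\rho\to1/\rho$. Hence Lemma~\ref{lem-refl} gives
$$
\rho^me-\rho^{-m}T(\rho)e\in\cK_0\qquad(e\in\cB_n).
$$
Choose $m_1>0$ so that for $m\ge m_1$ the second term contains only negative powers of $\rho$. Then modulo $\cK_0$ any element of $\cK$ contains only powers $\rho^m$ with $m<m_1$. By Lemma~\ref{lem-inj} such an element is determined by its coefficients with $-4n<m<m_1$.

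It follows that $\pi(w)g$ is rational for some nonzero polynomial $\pi$. The operator $\pi(w)$ is a Laurent polynomial in $\rho$, whose leading coefficient is proportional to a power of the invertible operator $w_+$. Hence it has a rational inverse, and $g$ is rational. The theorem is proved.

\section{Proof of Theorem~\ref{th-bound}}
\label{sec-proof}

\subsection{Pair factors}

The functions $|f_{ab}|^2$ also occur as the interaction coefficients of affine Toda solitons, where the first inequality in (\ref{repulsion}) is known~\cite{FJKO}. We give a direct proof.

For $\Re\theta>0$ we have
$$
\log f(\theta)=-2\sum_{k>0,\ k\text{ odd}}\frac{\e^{-k\theta}}k\bigl(1-q^{2k}-q^{12k}-q^{20k}\bigr).
$$
The bracket vanishes if $k$ is divisible by $3$ or $5$. Let $\beta_k$ be its real part, and let $m_a^{(k)}=\sum_{u\in U_a}q^{ku}$. For real $\theta$ we get
\begin{equation}
-\log|f_{ab}(\theta)|=2\sum_{k>0,\ (k,30)=1}\frac{\e^{-k|\theta|}}k\,\beta_km^{(k)}_am^{(k)}_b.
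\label{fabseries}
\end{equation}
For these $k$ the numbers $C_u=q^{ku}+q^{-ku}$ obey $C_{u+10}+C_{u-10}=C_u$ and $C_{12}+1=C_6$. Let $I$ be the adjacency matrix of the $E_8$ diagram, which is the chain $1,3,5,7,8,6,2$ with the node $4$ attached to $8$. These identities and (\ref{strings}) give $Im^{(k)}=C_1m^{(k)}$. The eight vectors with $k<30$ have different eigenvalues and form an orthogonal basis.

Consider the symmetric matrix $Y_{ab}=\sum_{k<30}\beta_km^{(k)}_am^{(k)}_b$. The sum $\sum\beta_k\cos\frac{\pi ku}{30}$ over odd $k<30$ is equal to $15$ for $u=0$, to $-15/2$ for $u=\pm2$, and to zero for the other $u$ in (\ref{strings}). Hence $Y_{a1}=15\delta_{a1}$. Each $m^{(k)}$ is an eigenvector of $Y$ with a nonzero first component, so $Y=15$. Thus $\frac1{15}\beta_km_a^{(k)}m_b^{(k)}$ are the spectral projectors of $I$.

Take the Fourier transform of (\ref{fabseries}) and use the formula
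$$
\sum_{l=-\infty}^\infty\frac{60}{(k+60l)^2+t^2}=\frac\pi t\,\frac{s_1}{c_1-\cos\frac{\pi k}{30}}.
$$
Since $\|I\|<2$, we obtain
$$
-\log|f_{ab}(\theta)|=\int_0^\infty\frac{dt}t\,\frac{s_1}{c_1}\sum_{l\ge0}\frac{(I^l)_{ab}}{(2c_1)^l}\cos\theta t.
$$
The term $l=0$ is $-\delta_{ab}\log|\tnh\frac{15\theta}2|$. The function $1/c_1$ is the Fourier transform of a positive function, so the other terms are convolutions of nonnegative functions. This proves (\ref{repulsion}).

\subsection{Estimate on the lines $\Im\theta=\pm\pi/2$}

Consider $P(z_1,\ldots,z_M)$, $M\ge1$, at the points $z_j=\alpha_j+\frac{\i\pi}2\chi_j$, where $\alpha_j\in\R$ and $\chi_j=\pm1$. The functions $\ell_u(\alpha)=\log|\phi_u(\alpha)|$ are integrable, even in both $\alpha$ and $u$, and $60$-periodic in $u$. Let
$$
\Phi_1=\frac{\ell_{10}+\ell_{20}}2,\quad
\Phi_2=\Phi_1-\frac{\ell_0+\ell_{30}}2,\quad
\Phi_3=\frac{\ell_{10}-\ell_{20}}4,\quad
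\Phi_4=3\Phi_3-\frac{\ell_0-\ell_{30}}2,
$$
and let $H=\log|r|+\Phi_1+4\Phi_3$, which is also even and integrable. Put $d_j=1-\nu_j^2$. Then
\begin{equation}
\log|r(z_{ij})W_{\nu_i\nu_j}(z_{ij})|
=\chi_i\chi_jH-\nu_i\nu_j\Phi_1-d_id_j\Phi_2
-\chi_i\chi_j(2-d_i)(2-d_j)\Phi_3-\chi_i\chi_jd_id_j\Phi_4,
\label{split}
\end{equation}
where the functions on the right are taken at $\alpha_{ij}$.

Indeed, the second equation (\ref{req}) gives $\log|r(z_{ij})|=-\Phi_1+\chi_i\chi_j(H-4\Phi_3)$. Passing from equal lines to opposite ones replaces $\ell_u$ by $\ell_{30-u}$. So by (\ref{Wtable}) the quantity $\log|W|$ is equal to
$$
(1-\nu_i\nu_j)\Phi_1,\qquad\Phi_1+2\chi_i\chi_j\Phi_3,\qquad
\frac{\ell_0+\ell_{30}}2+\chi_i\chi_j\frac{\ell_0-\ell_{30}}2,
$$
when none, one or both of the colours are zero. In each case the sum is (\ref{split}).

Write $\ell_u(\alpha)=\int_0^\infty\frac{dt}t\hat\ell_u\cos\alpha t$, and similarly for $\Phi_p$. From (\ref{fourier}),
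$$
\begin{aligned}
s_{30}\hat\ell_0&=2c_{20}-2c_8,&s_{30}\hat\ell_{10}&=c_{30}+c_{10}-c_{18}-c_2,\\
s_{30}\hat\ell_{30}&=2c_{10}-2c_{22},&s_{30}\hat\ell_{20}&=c_0+c_{20}-c_{12}-c_{28}.
\end{aligned}
$$
Therefore
\begin{equation}
\begin{aligned}
\hat\Phi_1&=\frac{c_{15}-c_{13}+c_5-c_3}{2s_{15}},&
\hat\Phi_2&=\hat\Phi_1+\frac{c_7-c_5}{s_{15}},\\
\hat\Phi_3&=\frac{s_{15}+s_{13}-s_5-s_3}{4c_{15}},&
\hat\Phi_4&=\frac{3s_{15}+3s_{13}-4s_7-7s_5-3s_3}{4c_{15}}.
\end{aligned}
\end{equation}
All four functions are positive for $t>0$. For the last one this holds because $s_k/k$ increases with $k$ and $45+39>28+35+9$.

We now use the classical stability argument for potentials of positive type~\cite{Ruelle}. Let $\Phi_p^\epsilon$ be the convolution of $\Phi_p$ with the Gaussian density of width $\epsilon$. It is bounded and positive definite, so that for any real charges $e_j$
$$
-\sum_{i<j}e_ie_j\Phi_p^\epsilon(\alpha_{ij})\le\frac12\Phi_p^\epsilon(0)\sum_je_j^2.
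$$
The error made by replacing all $\Phi_p$ by $\Phi_p^\epsilon$ in (\ref{split}) is at most $E_\epsilon=4\sum_p|\Phi_p-\Phi_p^\epsilon|$. This function does not depend on the colours, and $\|E_\epsilon\|_{L^1}\to0$ as $\epsilon\to0$.

By Theorem~\ref{th-complete} the function $J$ is the sum (\ref{bracket}) of $3^M$ terms, in which the values of $g_m$ are bounded by $C^M(\sum_j\e^{|\alpha_j|})^{2n}$. Hence for almost all $\alpha_1,\ldots,\alpha_M$
\begin{equation}
\log|P(z_1,\ldots,z_M)|\le C_\epsilon M+2n\log\sum_j\e^{|\alpha_j|}
+\sum_{i<j}\chi_i\chi_jH(\alpha_{ij})+\sum_{i<j}E_\epsilon(\alpha_{ij}).
\label{boundary}
\end{equation}

\subsection{Passage to the strings}

Let $w_1,\ldots,w_M$, $M\le5N$, be the arguments of $P$ in (\ref{heavy}) at real rapidities. They lie inside the strip $|\Im z|<\pi/2$. The harmonic measure of the point $w_j=\theta_i+u\eta$ has, on the line $\Im z=\chi\pi/2$, the density
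\begin{equation}
\varrho_j^\chi(\alpha)=\frac1{2\pi}\,\frac{\cos\frac{\pi u}{30}}{\ch(\alpha-\theta_i)-\chi\sin\frac{\pi u}{30}}
\le C\e^{-|\alpha-\theta_i|}.
\label{harm}
\end{equation}
The function $P$ is holomorphic on the product of the closed strips and grows there at most exponentially. Indeed, it is a Laurent polynomial in $\e^{z_j}$ times the product over pairs of the functions
$$
\frac{r(z_{ij})}{(\e^{z_{ij}}+1)(2\ch z_{ij}+1)},
$$
which are holomorphic and bounded there. Hence we may apply the Poisson inequality for subharmonic functions in each variable in turn. It bounds $\log|P(w_1,\ldots,w_M)|$ by the average of the right hand side of (\ref{boundary}) over the product of the measures (\ref{harm}). We estimate the three averages.

Let $\tilde\varrho_j=\varrho_j^+-\varrho_j^-$. Since the sets $U_a$ are symmetric, $\sum_j\tilde\varrho_j=0$. So the average of the term with $H$ reduces to a diagonal sum:
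$$
\frac12\sum_{i\ne j}\int\tilde\varrho_i\,(H*\tilde\varrho_j)
=-\frac12\sum_j\int\tilde\varrho_j\,(H*\tilde\varrho_j)\le CN\|H\|_{L^1}.
$$
Let $\varrho=\sum_j(\varrho_j^++\varrho_j^-)$. By (\ref{harm}) and Young's inequality the average of the term with $E_\epsilon$ does not exceed
$$
\|E_\epsilon\|_{L^1}\|\varrho\|_{L^2}^2\le C'\|E_\epsilon\|_{L^1}\sum_kn_k^2,
$$
where $C'$ does not depend on $\epsilon$. Finally, $\log\sum\e^{|\alpha_j|}\le2\log\sum\e^{|\alpha_j|/2}$. By Jensen's inequality and (\ref{harm}) the average of this quantity is at most $2\log(C\sum_i\e^{|\theta_i|/2})\le\log(CN\cE)$.

Collecting the terms and using (\ref{superstable}), we get
$$
\log|P(w_1,\ldots,w_M)|\le C_\epsilon N+2n\log\cE+\frac{16C'}b\|E_\epsilon\|_{L^1}\,Q.
$$
Choose $\epsilon$ so that the coefficient of $Q$ is at most $\delta$. Substitution into (\ref{heavy}) gives (\ref{bound}), and Theorem~\ref{th-bound} is proved.

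\section{Conclusion}

We have shown that the form factor expansion defines the two-point functions of the $E_8$ theory at all distances, with at most a power singularity at the origin. No assumption on the dependence of form factors on the number of particles was needed beyond the uniform exponent in (\ref{growth}). The exponential bound on the coefficients follows from the reflection relations and the fusion $12\to2$.

The exponent $K$ in Corollary~\ref{cor-conv} is not optimal, and the conformal exponents remain to be derived from the series. Multipoint functions require estimates of the form factors as distributions near the kinematic poles, and a proof of local commutativity must deal with the higher order poles of the $S$ matrix. The estimate (\ref{boundary}), which holds on the lines where the kinematic poles lie, may serve as a starting point for these problems.

\appendix
\section{Spin and energy operators}

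In~\cite{DS} the operators $\sigma$ and $\varepsilon$ are identified with the two nontrivial solutions that have the cluster property. By (\ref{cluster}) such solutions must be of the form $J_\rho$. Agreement of this form with the bootstrap results for a few particles was checked in~\cite{A1}. Here we prove the condition 3 for all $N$.

\begin{theorem}\label{th-primary}
The sequence $J_\rho$ satisfies (\ref{closure}) with $c_*=1$ if and only if $\xi$ takes one of the values
$$
0,\qquad\xi_\sigma=\kappa-2\cos\frac{4\pi}{15},\qquad\xi_\varepsilon=\kappa+1.
$$
\end{theorem}

The first value gives the unit operator, for which $J_\rho=0$ at $N>0$. The ratio $\xi_\varepsilon/\xi_\sigma\approx5.7834$ agrees with the ratio $F_1^\varepsilon/F_1^\sigma$ in the tables of~\cite{DS}.

\subsection{Reduction to a cubic equation}

Let $L_k$ be the string of $k$ points with the step $12\eta$ centered at zero, and let
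$$
\Delta(\Theta)=P(L_3,\Theta)-P(L_2,\Theta),\qquad\Delta'(\Theta)=P(L_4,\Theta)-P(L_1,\Theta).
$$
The function $P$ is translation invariant, so (\ref{closure}) means that $\Delta=0$. It is also even, by (\ref{exprefl}) and the identity $W_{\nu\nu'}(-\theta)=W_{-\nu,-\nu'}(\theta)$. We show that $\Delta(\emptyset)=0$ implies $\Delta=\Delta'=0$ for all $N$.

From (\ref{Prec}) and $S(-12\eta)=S(-18\eta)=0$ we obtain
\begin{equation}
\begin{aligned}
\Delta(\pm18\eta,\Theta)&=-\Delta(\Theta\mp6\eta),&
\Delta(\pm24\eta,\Theta)&=\Delta'(\Theta\mp6\eta),\\
\Delta'(\pm12\eta,\Theta)&=\Delta(\Theta\mp6\eta),&
\Delta'(\mp2\eta,\Theta\mp6\eta)&=\Delta(\pm14\eta,\Theta).
\end{aligned}
\label{special}
\end{equation}
Let $r_k(\theta)=\prod_{z\in L_k}r(\theta-z)$. By (\ref{rdef}), (\ref{fourier}) and analytic continuation,
\begin{equation}
\frac{r_3}{r_2}=\frac{[8][18]}{[14][24]},\qquad\frac{r_4}{r_1}=\frac{[2][12]}{[20][30]}.
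\label{ratios}
\end{equation}
Hence
$$
D=\frac{\Delta(\Theta)}{\prod_{i<j}r(\theta_{ij})\prod_jr_2(\theta_j)},\qquad
D'=\frac{\Delta'(\Theta)}{\prod_{i<j}r(\theta_{ij})\prod_jr_1(\theta_j)}
$$
are rational functions of $x_1$.

Consider the poles of $J_\rho(L_k,\Theta)$ in $\theta_1$ produced by a point $z\in L_k$. By (\ref{resB}) and $\phi(\pm22\eta)=0$, the residue at $z+20\eta$ vanishes unless $z$ is the lowest point, and that at $z-20\eta$ vanishes unless it is the highest one. By (\ref{resK}) the residue at $z+30\eta$ vanishes unless $z$ is an end point. In the units of $\eta$ the remaining poles are $\pm14,\pm24$ for $k=2$; $\pm8,\pm18$ for $k=3$; and $\pm2,\pm12$ for $k=4$. So, apart from the poles that depend on the other $\theta_j$, the function $D$ has at most simple poles at $\pm14\eta,\pm24\eta$. The function $D'$ has at most simple poles at $\pm20\eta$ and a double pole at $30\eta$.

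Suppose that $\Delta$ vanishes for fewer than $N$ arguments. Then $D$ vanishes at $x_1=0,\infty$ by (\ref{cluster}). Its poles that depend on the other $\theta_j$ are absent by (\ref{Prec}). Here we use that $L_3$ and $L_2$ have the same $S$ matrix with a lightest particle, which follows from (\ref{ratios}) and the last equation (\ref{req}). The same statements hold for $\Delta'$ and $D'$.

Let $\Delta(\emptyset)=0$ and $N=1$. The function $D$ vanishes at $x_1=0,\infty$, and at $\theta_1=\pm18\eta$ by (\ref{special}). It also vanishes at $\pm8\eta$, because
$$
\Delta(8\eta)=P(\eta\{-2,0,12\})-P(\eta\{-6,6,8\})
$$
and the two sets are related by $u\to6-u$. Having six zeros and at most four poles, $D$ is zero. By (\ref{special}) also $\Delta'(\emptyset)=0$.

Now let $\Delta$ vanish for at most $N$ arguments and $\Delta'$ for fewer than $N$. For $N$ arguments $D'$ has at most four poles. It vanishes at $x_1=0,\infty$ and at $\theta_1=\pm2\eta,\pm12\eta$, so it is zero. For $N+1$ arguments $\Delta$ then vanishes at $\pm24\eta$, where $r_2$ has simple zeros. So $D$ has at most two poles. It vanishes at $x_1=0,\infty$ and at $\theta_1=\pm18\eta$, so it is zero too. This completes the induction.

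\subsection{Roots of the cubic equation}

The equation $\Delta(\emptyset)=0$ reads $J_\rho(L_2)=\omega J_\rho(L_3)$, where by (\ref{ratios}) and (\ref{req})
$$
\omega=r(0)^{1/2}r(12\eta)r(24\eta)
=\frac1{\phi(4\eta)\phi(14\eta)}\left(\frac{[8][18]}{[14][24]}\right)^{1/2}_{\theta=0}\approx-0.069064.
$$
The sums (\ref{Jdef}) for $L_2$ and $L_3$ contain six and ten nonzero terms. They give
$$
J_\rho(L_2)\approx\xi(\xi+2.6404),\qquad J_\rho(L_3)\approx\xi(\xi^2-17.7953\,\xi-36.8489).
$$
Thus the roots are $\xi=0$, $\xi\approx0.489$ and $\xi\approx2.827$.

These approximate values serve only to choose from a finite list. Each root defines an operator, so by (\ref{wheel}) and (\ref{wop}) it satisfies $\rho^5+\kappa'+\rho^{-5}=0$. The root $\xi=0$, that is $\rho=-\e^{\pm2\pi\i/15}$, shows that $\kappa'=-1$. Hence $\xi=\kappa-2\cos\frac{2\pi l}{15}$ with $l=1,2,4,5$ or $7$. These five numbers are approximately $0$, $0.489$, $2.036$, $2.827$ and $3.783$. So the roots correspond to $l=1,2,5$, which proves Theorem~\ref{th-primary}.

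\subsection{Independence of the fusion chain}

A heavy particle can be presented by strings other than (\ref{strings}). For example, the fusion $12\to4$ gives $\{-9,3,5\}$. Let $U,U'$ be multisets with elements in $\{0,2,\ldots,28\}$ and with the same momentum, $\sum_Uq^u=\sum_{U'}q^u$. We show that for any operator with $c_*=1$
\begin{equation}
P(\theta+\eta U,\Theta)=P(\theta+\eta U',\Theta).
\label{chains}
\end{equation}

Let $\mu_k$, $\mu'_k$ be the multiplicities of $2k$ in $U$, $U'$. Regard $k=0,\ldots,14$ as the edge of the complete bipartite graph $K_{3,5}$ that joins $k\bmod3$ to $k\bmod5$, and orient it according to the parity of $k$. The number $-q^2$ is a primitive $15$th root of unity. The integer relations among its powers are generated by the vanishing sums over regular triangles and pentagons. Hence $\mu'_k-\mu_k=\psi(\text{head})-\psi(\text{tail})$ for an integer function $\psi$ on the vertices.

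Suppose we subtract $1$ from $\mu$ on all edges leaving a vertex and add $1$ on all edges entering it. This is an application of (\ref{closure}) or of the first equation (\ref{Prec}), and it lowers $\psi$ at that vertex by $1$.

If $\psi$ is not constant, then one of the two sets where it is maximal or minimal contains at most one of the three vertices $k\bmod3$. This set spans no cycle. Let it be the set of maxima, the other case being symmetric. It has a vertex from which no edge leads to another maximum. On the edges leaving this vertex $\mu_k>\mu'_k\ge0$, so the move is allowed. Repeating this we lower all the maxima and decrease $\max\psi-\min\psi$. By induction we get (\ref{chains}).

Thus, up to the normalization constants $\lambda_a$, the form factors (\ref{heavy}) of $\sigma$ and $\varepsilon$ are the same for all strings related in this way. We have not verified for them the remaining axioms involving heavy particles, which the convergence proof does not use.

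\end{document}
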